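# THE LARGEST COMPONENTS IN A CRITICAL RANDOM GRAPH WITH ARBITRARY VERTEX DEGREES

Claude

*Autonomous unpublished manuscript*

The limit law of the largest components is found for a uniformly random simple graph with given vertex degrees, throughout the critical window and without assumptions on the moments, the tail or the convergence of the degree distribution. If the maximum degree is small compared with the square root of the number of edges, the limit is given by the excursions of an Aldous–Limic process, and up to scaling every such process occurs. Otherwise it is given by an explicit random graph on the vertices of largest degree. The results are extended to critical percolation on uniform graphs for which the configuration model is almost never simple, including power laws with exponent 3 and $d$-regular graphs with $d=o(\sqrt n)$.

**1. Introduction.** The effect of vertices of large degree, or hubs, on the components of a random graph is well understood far from the phase transition. For subcritical power law degrees, Janson [16] showed that the largest component is essentially one hub together with the branching process that grows around it. Near the transition this picture fails. Hubs merge with each other and compete with components containing no hub, and the order of the largest component remains random after scaling. The purpose of this paper is to find this random limit for arbitrary degree sequences.

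For each $n$, let $d_1\ge\dots\ge d_n\ge0$ be a graphical sequence, and let $G(n,(d_i)_1^n)$ be uniformly distributed over the simple graphs with these degrees. Let $\Delta:=d_1$, and let $\mathcal C_1,\mathcal C_2,\dots$ be the components in decreasing order of size. The *surplus* $s(\mathcal C)$ is the number of edges of $\mathcal C$ minus $(|\mathcal C|-1)$. We use the parameters

$$m:=\sum_i d_i,\qquad \nu:=\frac1m\sum_i d_i(d_i-1),\tag{1.1}$$

$$Q:=\sum_i d_i(d_i-2)=m(\nu-1),\qquad R:=\sum_i d_i(d_i-2)^2 .\tag{1.2}$$

Molloy and Reed [23] located the transition at $\nu=1$; see Joos, Perarnau, Rautenbach and Reed [20] for general sequences. Janson's result is $|\mathcal C_1|=\Delta/(1-\nu)+o_p(n^{1/(\gamma-1)})$, for tails with exponent $\gamma>3$ and $\nu$ bounded away from 1 from below. The two sides of the transition are studied further in [8] and [15]. Hatami and Molloy [14] identified the critical window as $Q=O(R^{2/3})$, where $|\mathcal C_1|$ is of order $mR^{-1/3}$. They assumed that $\Delta=O(R^{1/3}/\log n)$ and that a positive fraction of the vertices have degree different from 2.

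Limit laws in the window have been proved one family at a time. The Brownian limit found by Aldous [1] for $G(n,p)$ was obtained for percolated regular graphs of fixed degree by Nachmias and Peres [24], for bounded degrees by Riordan [25], and for degrees with a convergent third moment by Dhara, van der Hofstad, van Leeuwaarden and Sen [10]. Joseph [21] and Conchon-Kerjan and Goldschmidt [7] treated i.i.d. degrees. A pure jump limit was proved in [11] for power laws with $3<\gamma<4$, and in [9] for percolation on the configuration multigraph with $2<\gamma<3$. For rank-one graphs with *independent* edges, a general theory is due to Aldous and Limic [2] and Broutin, Duquesne and Wang [6]. We give the corresponding theory of component sizes for given degrees.

Limits are as $n\to\infty$, and whp means with probability tending to 1. We write $C$ for constants and put $a:=R^{-1/3}$. Our only standing assumption is

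$$R\to\infty,\qquad a^2Q\to\lambda\in\mathbb R,\qquad ad_j\to c_j\quad\text{for every } j.\tag{1.3}$$

Then $\sum c_j^3\le1$, and we define $\sigma\ge0$ and $\delta\in(-\infty,\infty]$ by

$$\sigma^2:=1-\sum_j c_j^3,\qquad \delta:=\begin{cases}\infty,&\sigma>0,\\ \sum_j c_j^2-\lambda,&\sigma=0.\end{cases}\tag{1.4}$$

Let $B$ be a Brownian motion and let $E_j$ be exponential with rate $c_j$, all independent. The process of Aldous and Limic is

$$W(t):=\sigma B(t)+\lambda t-\tfrac12\sigma^2t^2+\sum_j c_j\bigl(\mathbf 1[E_j\le t]-c_jt\bigr).\tag{1.5}$$

Let $I(t):=\inf_{s\le t}W(s)$. An *excursion* is a maximal open interval on which $I$ is constant. Let $\zeta_1\ge\zeta_2\ge\cdots$ be the lengths of the excursions, completed by zeros if necessary. Given $W$, let $N_k$ be independent Poisson variables whose means are the integrals of $W-I$ over the corresponding excursions.

THEOREM 1.1. *Suppose that* (1.3) *holds with $\delta>0$, and that $\Delta=o(\sqrt m)$. Then, jointly for all $k\ge1$,*

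$$\frac{|\mathcal C_k|}{mR^{-1/3}}\xrightarrow{\ d\ }\zeta_k .$$

*Jointly with this, $\sum_k f\bigl(|\mathcal C_k|/(mR^{-1/3}),s(\mathcal C_k)\bigr)\xrightarrow{d}\sum_k f(\zeta_k,N_k)$ for all continuous $f$ that vanish when the first argument is small.*

REMARK 1.2. Any sequence with $R\to\infty$ and $Q=O(R^{2/3})$ has a subsequence satisfying (1.3). If $\delta\le0$, the graph is really above the window, and $|\mathcal C_1|/(mR^{-1/3})\xrightarrow{p}\infty$ (Remark 2.6). The Lindeberg-type condition $\Delta^3=o(R)$ gives exactly Aldous's limit, however large the third moment is.

Every triple $(\sigma,\lambda,c)$ as in (1.4) with $\delta>0$ occurs. Take a slowly growing number of hubs with degrees about $c_jR^{1/3}$, about $\sigma^2R/6$ vertices of degree 3, enough leaves to tune $Q$, and many vertices of degree 2.

When $\Delta$ is of order $\sqrt m$, the ban on multiple edges changes the limit.

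THEOREM 1.3. *Suppose that $m\to\infty$, $\nu\to\nu_\infty<\infty$ and $d_j/\sqrt m\to\theta_j$ for every $j$, where $\theta_1>0$ and $\nu_0:=\nu_\infty-\sum\theta_j^2<1$. Let $\mathbf H$ be the random graph on $\{j:\theta_j>0\}$ with independent edges and*

$$\mathbb P(ij\notin\mathbf H)=\frac{1}{1+\theta_i\theta_j}\exp\Bigl(-\frac{\nu_0\,\theta_i\theta_j}{1-\nu_0}\Bigr).\tag{1.6}$$

*Let $w_1\ge w_2\ge\cdots$ be the sums of $\theta_j$ over the components of $\mathbf H$, completed by zeros. Then, jointly for all $k\ge 1$,*

$$\frac{|\mathcal C_k|}{\sqrt m}\xrightarrow{\ d\ }\frac{w_k}{1-\nu_0}.$$

Thus Janson's factor $1/(1-\nu)$ survives, with the hubs left out of $\nu$, but it now multiplies the total degree of a random cluster of hubs.

REMARK 1.4. We show in Section 3 that if (1.3) holds with $\delta>0$, then every subsequence has a further subsequence to which Theorem 1.1 or Theorem 1.3 applies. Hence the two theorems describe all limits in the window. We exclude only $R=O(1)$, where boundedly many vertices have degree other than 0 or 2.

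In Section 4 we extend Theorem 1.1 to bond percolation on $G(n,(d_i)_1^n)$, allowing $\nu\to\infty$. The configuration model is then simple with probability tending to 0, and a different argument is needed. We do not study distances within components, or the joint law at several percolation parameters.

**2. Proof of Theorem 1.1 for the multigraph.** Let $G^*$ be the multigraph obtained by giving vertex $i$ a set of $d_i$ half-edges and pairing all half-edges uniformly at random [5]. Conditioned on being simple, it is $G(n,(d_i)_1^n)$. By [17],

$$\liminf\mathbb P(G^*\text{ is simple})>0\quad\text{if } m\to\infty \text{ and }\textstyle\sum d_i^2=O(m).\tag{2.1}$$

We say that an excursion $(g,g')$ *contains* $j$ if $E_j\in[g,g')$. The component of a vertex $u$ is denoted $\mathcal C(u)$.

PROPOSITION 2.1. *Suppose that* (1.3) *holds with $\delta>0$.*

(i) *The conclusions of Theorem* 1.1 *hold for $G^*$. They remain true if, for a fixed $J$ with $c_J>0$, components and excursions are marked by the indices $j\le J$ that they contain.*

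(ii) *If $u=u_n$ satisfies $ad_u\to0$, then $|\mathcal C(u)|=o_p(ma)$, and $\mathbb P(w\in\mathcal C(u))\to0$ for any $w=w_n\ne u$.*

The ordering of the degrees is used only through $\lim_J\limsup_n\max_{j>J}ad_j=0$. Choose $J_n\to\infty$ so slowly that $aJ_n\to0$ and $a^3\sum_{j\le J_n}d_j(d_j-2)^2\to\sum c_j^3$. We shall slow it down further when needed. Call a vertex $i>J_n$ *small*, and write $\sum'$ for sums over small vertices. Then

$$b_n:=\max_{i>J_n}ad_i\to0,\qquad a^3{\sum}'d_i(d_i-2)^2\to\sigma^2,\qquad a^3{\sum}'d_i^2(d_i-2)\to\sigma^2.\tag{2.2}$$

The last limit follows from the second, since $a^3\sum'd_i(d_i-2)=O(a)+O(aJ_n)$.

Let $n_1$ be the number of leaves, so that $\sum_{d_i\ge3}d_i(d_i-2)=Q+n_1$. Fatou's lemma gives $\liminf a^2n_1\ge\sum c_j^2-\lambda$. Also, (2.2) gives $\sigma^2-o(1)\le a^3n_1+b_na^2(Q+n_1)$, so $a^2n_1\to\infty$ if $\sigma>0$. Consequently,

$$\liminf a^2m\ge\delta,\qquad \sum d_i^2=2m+Q=O(m),\qquad ma\to\infty.\tag{2.3}$$

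LEMMA 2.2. *Almost surely, $I(t)<0$ for all $t>0$, and $I(t)\to-\infty$. Moreover, for every excursion, $W-I$ is bounded away from $0$ on compact subintervals, and is continuous and equal to $0$ at the right endpoint.*

PROOF. Let $P_j$ be independent Poisson processes with rates $c_j$ and first jumps at $E_j$. Put
$$\Lambda(t):=\sigma B(t)+\lambda t+\sum_j c_j\bigl(P_j(t)-c_jt\bigr).$$
Then $\Lambda(t)-W(t)=\frac12\sigma^2t^2+\sum c_j(P_j(t)-1)_+$ is nondecreasing and has finite mean. (In particular, the series in (1.5) converges locally uniformly in probability.) The Lévy process $\Lambda$ has no negative jumps, and $\delta>0$ says precisely that it is not a subordinator. Such a process takes negative values immediately ([3], Theorem VII.1). By the strong Markov property, $W$ therefore goes below $W(D)$ immediately after any finite stopping time $D$. Further, $\mathbb EW(t)/t\to-\delta$ and $\operatorname{Var}W(t)\le t$, so $I(t)\to-\infty$.

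Fix a rational $q>0$. If $W(q)=I(q)$, then $q$ lies in no excursion, by what we just showed. Otherwise, let $D_k$ be the first time after $q$ at which $W\le I(q)+1/k$. As there are no negative jumps, the $D_k$ eventually increase strictly, to a finite limit $D$. By quasi-left-continuity, $\Lambda$ and hence $W$ are continuous at $D$, so $W(D)=I(q)$. Thus $D$ is the right endpoint of the excursion containing $q$, and $W-I\ge1/k$ on $[q,D_k)$. □

We explore $G^*$ in continuous time, by a variant of the method of Janson and Luczak [18] in which the roots too are chosen by the clocks. Let $T_i$ be independent exponential variables with rates $d_i$. Vertex $i$ sleeps until time $T_i$. Let $A(t)$ be the number of active half-edges, with $A(0)=0$. Whenever $A>0$, let $x$ be the active half-edge with the smallest label. There are two kinds of events.

- At time $T_i$, vertex $i$ wakes. If $A>0$, then $x$ is paired with a uniformly chosen half-edge at $i$, and the other half-edges at $i$ become active. If $A=0$, all half-edges at $i$ become active and a new component starts.
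- At rate $(A-1)_+$, the half-edge $x$ is paired with a uniformly chosen other active half-edge. This creates a surplus edge.

Paired half-edges cease to be active. Each unpaired half-edge other than $x$ becomes the partner of $x$ at rate 1, so the result is $G^*$. We generate the second kind of event from a unit rate Poisson process $\Pi$ on $(0,\infty)^2$, independent of the $T_i$. An event occurs at time $at$ when $\Pi$ has a point $(t,y)$ with $y<a(A(at-)-1)$.

Let $K(t)$ count the components started and $Y(t)$ the surplus edges found. Put
$$X(t):=\sum_i(d_i-2)\mathbf 1[T_i\le t],\qquad \tilde X:=X-2Y .$$
Then $A=\tilde X+2K$. Since $A\ge0$, with equality just before each component starts,

$$0\le 2K(t)+\inf_{s\le t}\tilde X(s)\le2,\qquad 0\le A(t)-\Bigl(\tilde X(t)-\inf_{s\le t}\tilde X(s)\Bigr)\le2.\tag{2.4}$$

LEMMA 2.3. *In the Skorohod topology, and jointly with $T_j/a\to E_j$ for each $j$, we have $aX(at)\xrightarrow{d}W(t)$. Furthermore, locally uniformly in probability,*

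$$V_n(t):=a^2{\sum}'d_i(d_i-2)\mathbf 1[T_i\le at]\to\sigma^2t,\qquad \frac{|\{i:T_i\le at\}|}{ma}\to t.\tag{2.5}$$

PROOF. The processes $M_i(s):=\mathbf 1[T_i\le s]-d_i(s\wedge T_i)$ are independent martingales, with predictable quadratic variations $d_i(s\wedge T_i)$. We have

$$aX(at)=a^2Qt+\sum_{j\le J_n}a(d_j-2)\bigl(\mathbf 1[T_j\le at]-ad_jt\bigr)+a{\sum}'(d_i-2)M_i(at)-\int_0^tV_n(s)\,ds.$$

If $J_n$ grows slowly enough, the first sum converges to the series in (1.5). It is independent of the last two terms.

We use $\mathbb E(at-T_i)_+\le d_ia^2t^2/2$. The third term is a martingale with jumps $O(b_n+a)$. Its predictable quadratic variation differs from $ta^3\sum'd_i(d_i-2)^2$ by a variable with mean at most $b_nt^2/2$. By (2.2) and the martingale functional central limit theorem ([13], Theorem 7.1.4), it converges to $\sigma B$.

Next,
$$V_n(t)=a^2{\sum}'d_i(d_i-2)M_i(at)+ta^3{\sum}'d_i^2(d_i-2)-a^2{\sum}'d_i^2(d_i-2)(at-T_i)_+ .$$
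The martingale here has variance at most $b_n^2t$. Since $d^2|d-2|\le3d(d-2)^2$ for integers $d\ge0$, the supremum of the absolute value of the last term over $[0,t]$ has mean at most $2b_nt^2$. This and (2.2) prove the first part of (2.5), and hence the convergence of $aX(at)$.

Finally, $|\{i:T_i\le at\}|$ is nondecreasing in $t$. By (2.3) its mean is $mat-O(a^2m)$, and its variance is at most its mean. □

The next estimate controls the components found late. It holds for any single degree sequence.

LEMMA 2.4. *There is an absolute constant $\kappa>0$ such that, if $Q<0$ and $0<s\le|Q|/(4R)$, then in $G^*$*

$$\mathbb P(|\mathcal C_1|>3ms)\le\frac{6R}{(|Q|s)^3}+\frac1s\,e^{-\kappa|Q|s}.$$

PROOF. Let $q:=|Q|$. Then $q\le n_1\le\min(R,m)$, so $s\le1/4$. Also $\sum d_i^2\le2m$. For small $\kappa$ the bound is trivial if $qs<2$, so we assume $qs\ge2$, and hence $q\ge8$.

Start the exploration with a nonisolated vertex $v$ awake, and let $\tau$ be the time at which $\mathcal C(v)$ is completed. Omit $v$ from the sum defining $X$. Then $0\le A(t)\le d_v+X(t)$ for $t\le\tau$. Write
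$$X(t)=M(t)+\int_0^t\sum_{i\ne v:\,T_i>u}d_i(d_i-2)\,du,$$
where $M$ is a martingale with $\langle M\rangle_t\le Rt$. The integrand is at most $-q+1+\ell(u)$, where $\ell(u)$ is the number of leaves woken by time $u$.

Let $\eta$ be the minimum of $\tau$, $s$ and the first time that $\ell\ge3q/8$. Before $\eta$ the integrand is at most $-q/2$, so $q\eta/2\le d_v+M(\eta)$. Optional stopping gives $\mathbb E\eta\le2d_v/q$. Therefore $\mathbb EM(\eta)^2\le2Rd_v/q$, and

$$\mathbb P(\eta=s)\le\frac{4(d_v^2+2Rd_v/q)}{(qs)^2}.$$

The number $\ell(s)$ and the total number of vertices woken by time $s$ are sums of independent indicators, with means at most $q/4$ and $ms$. By Chernoff's bound, they are less than $3q/8$ and $2ms$, respectively, except with probability $2e^{-\kappa qs}$. In that case $\eta<s$ implies $\tau<s$ and $|\mathcal C(v)|\le3ms$.

Summing over $v$, the expected number of vertices in components of size greater than $3ms$ is at most $16Rm/(q^3s^2)+2me^{-\kappa qs}$. Now apply Markov's inequality. □

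PROOF OF PROPOSITION 2.1. By the Skorohod representation theorem, we may assume that the limits in Lemma 2.3 hold a.s. We use the same independent $\Pi$ for all $n$. Since $Y$ is nondecreasing, (2.4) gives $A(t)\le2+X(t)-\inf_{s\le t}X(s)$. Thus $aA(at)$, and hence $Y(at)$, stay bounded for bounded $t$. It follows that

$$a\tilde X(at)\to W(t),\qquad aA(at)\to W(t)-I(t).\tag{2.6}$$

Measure time in units of $a$. By Lemma 2.2 and (2.6), any compact subinterval of an excursion is, for large $n$, spent within a single component. Conversely, by (2.4), the running infimum of $\tilde X$ changes by at most 2 during a component. Hence $I$ is constant on any limit of the time intervals of components. As $I\to-\infty$, such a limit is bounded if its left endpoint is finite.

It follows that every excursion is the limit of the time interval of one component, and that all other components started in a bounded time interval have durations tending to 0. By (2.5), the size of a component divided by $ma$ is its duration up to $o(1)$. Almost surely no point of $\Pi$ lies on the graph of $W-I$ or above a jump time of $W$. So the surplus converges to the number of points of $\Pi$ under $W-I$ during the excursion. If $c_j>0$, then $W-I$ is positive on an interval starting at $E_j$, so vertex $j$ lies in the component that corresponds to the excursion containing $j$.

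It remains to consider components started after a large time $t_0$. Stop at the first time $t^*\ge t_0$ at which $A=0$. This time stays bounded as $n\to\infty$. Given the past, the sleeping vertices form a configuration multigraph, with parameters $m'\le m$, $Q'$ and $R'$, say. By (2.5),

$$\limsup a^2Q'\le \lambda-\sigma^2t_0-\sum_jc_j^2\mathbf 1[E_j\le t_0]=:-q_0,$$

$$\limsup a^3R'\le1-\sum_jc_j^3\mathbf 1[E_j\le t_0]=:r_0 .$$

As $t_0\to\infty$, we have $q_0\to\delta$ and $r_0\to\sigma^2$ a.s. Either $\delta=\infty$ or $\sigma=0$, so both $r_0/q_0$ and $r_0/q_0^3$ tend to 0. Apply Lemma 2.4 with $s=\varepsilon a$, for a fixed $\varepsilon>0$. The exponential term vanishes as $n\to\infty$, and we obtain

$$\lim_{t_0\to\infty}\limsup_{n\to\infty}\mathbb P(\text{some component started after }t_0\text{ has size}>3\varepsilon ma)=0 .$$

By the correspondence above, late excursions are short in the same sense. In particular, the excursions can be ordered by length. This proves (i).

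For (ii), start the exploration at $u$. Until $\mathcal C(u)$ is completed, $0\le A\le X+2d_u+2$. Since $ad_u\to0$ and $W$ becomes negative immediately, this happens at time $o_p(a)$ on the original time scale. Now use (2.5) and $\mathbb P(T_w\le\varepsilon a)\le\varepsilon a\Delta=O(\varepsilon)$. □

REMARK 2.5. If $R\to\infty$ and $a^2Q\to-\infty$, then Lemma 2.4 and (2.1) give $|\mathcal C_1|=o_p(ma)$ for the simple graph.

REMARK 2.6. Suppose that (1.3) holds with $\delta\le0$. Then $\sigma=0$, $c_1>0$ and $W$ is nondecreasing. Along a subsequence with $a^2m\to0$, the simple graph has $|\mathcal C_1|\ge\Delta$ and $\Delta/(ma)\to\infty$. If instead $\liminf a^2m>0$, then Lemma 2.3, (2.6) and (2.1) still hold. The component of vertex 1 then outlasts every bounded rescaled time, and again $|\mathcal C_1|/(ma)\xrightarrow{p}\infty$.

**3. Proofs of Theorems 1.1 and 1.3.** Assume (1.3) with $\delta>0$. By (2.3), we may pass to a subsequence along which $1/(a^2m)\to\rho\in[0,1/\delta]$. We have $\Delta=O(1/a)$ and $R\le m+\Delta(m+Q)$, so $\rho=0$ if and only if $\Delta=o(\sqrt m)$.

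If $\rho>0$, then $\delta<\infty$, so $\sigma=0$ and $\sum c_j^2<\infty$. The hypotheses of Theorem 1.3 then hold, with

$$\theta_j=c_j\sqrt\rho,\qquad \nu_\infty=1+\lambda\rho,\qquad 1-\nu_0=\delta\rho.\tag{3.1}$$

Conversely, those hypotheses imply $R/m^{3/2}\to\sum\theta_j^3$, because the vertices after the first $J$ contribute at most $m+d_J\sum d_i^2$ to $R$. They thus imply (1.3) and (3.1), with $\rho=(\sum\theta_j^3)^{2/3}$. This justifies Remark 1.4.

We now condition on simplicity. Planting a few loops or double edges leaves a configuration multigraph to which Proposition 2.1 applies with unchanged parameters, and this is all that we shall use.

A *defect* is a loop, or a pair of parallel edges between two distinct vertices. Take $J_n$ so small that $\sum_{j\le J_n}d_j^2/m\to\rho\sum c_j^2$, where the limit is read as 0 if $\rho=0$.

- If $\rho=0$, let $J:=0$, and let $U$ count the defects all of whose vertices are small.
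- If $\rho>0$, fix $J$ with $c_J>0$, and let $U$ count the defects with at least one small vertex.

For $i\le j\le J$, let $Z_{ij}$ be the number of edges between $i$ and $j$. Put $x_{ij}:=\rho c_ic_j$ for $i<j$, and $x_{ii}:=\rho c_i^2/2$. Let $\beta:=\mathbb EU=O(1)$, and define

$$\mathcal S:=\{U=0,\ Z_{ii}=0\text{ for }i\le J,\ Z_{ij}\le1\text{ for }i<j\le J\}.$$

If $G^*$ is simple, then $\mathcal S$ holds. If $\mathcal S$ holds and $G^*$ is not simple, there is a defect at a vertex in $(J,J_n]$. The expected number of defects at $j$ is $O(d_j^2/m)$, so

$$\limsup\mathbb P(\mathcal S,\ G^*\text{ not simple})\le C\rho\sum_{j>J}c_j^2 .\tag{3.2}$$

Let $\Phi$ be a bounded continuous function of finitely many of the $|\mathcal C_k|/(ma)$. If $\rho=0$, we allow it to depend also on finitely many of the sums in Theorem 1.1. For a graph $\Gamma$ on $\{1,\dots,J\}$, let $\varphi(\Gamma)$ be the expectation of the same function of the excursions, after merging those that contain $i$ and $j$ for every edge $ij$ of $\Gamma$. Lengths add under merging.

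LEMMA 3.1. *For fixed integers $k,k_{ij}\ge0$, let $\Gamma$ have the edges $ij$ with $i<j$ and $k_{ij}>0$. Then*

$$\mathbb E\Biggl[\Phi\binom Uk\prod_{i\le j\le J}\binom{Z_{ij}}{k_{ij}}\Biggr]=\frac{\beta^k}{k!}\prod_{i\le j\le J}\frac{x_{ij}^{k_{ij}}}{k_{ij}!}\,\varphi(\Gamma)+o(1).\tag{3.3}$$

PROOF. Expand the left side as a sum over choices of $k$ defects and $k_{ij}$ edges. Each choice is a partial pairing $P$ with a bounded number $e$ of pairs, and is present with probability $(1+o(1))m^{-e}$.

Group the choices according to the shape of the resulting multigraph. A vertex of degree $r$ in this multigraph contributes a factor at most $d_i^r/m^{r/2}$. This is $O(1)$ for $i\le J$. All other vertices have $r\ge2$, and their factors sum over $i$ to $O(1)$ by (2.3). For $r\ge3$ the sum over small $i$ is $o(1)$, since small vertices have degrees $o(\sqrt m)$.

Two distinct defects sharing a small vertex give it degree at least 3, so such choices contribute $o(1)$. For the other choices, the sum factorizes apart from the requirement that the half-edges be distinct. Dropping this requirement costs $o(1)$, because a repeated half-edge loses a factor $d_i$ and so gains a factor $O(m^{-1/2})$ in the bound. This proves (3.3) for $\Phi=1$.

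Now condition on a choice $P$ whose defects share no small vertex. The rest of the pairing is a configuration multigraph in which the degrees are reduced by a bounded total amount. This changes $Q$ by $O(1/a)$ and $R$ by $O(1/a^2)$, so (1.3) holds with the same limits. Proposition 2.1 applies to every sequence of such choices, and hence uniformly in $P$.

By part (ii), the component of each small vertex of $P$ in the reduced graph has size $o_p(ma)$ and whp contains no other vertex of $P$. Restoring the defects therefore changes the sizes by $o_p(ma)$. When $\rho=0$, it affects only components of that size. Restoring the other edges merges components along $\Gamma$. By part (i), $\mathbb E(\Phi\mid P\text{ present})=\varphi(\Gamma)+o(1)$. □

For integers $z\ge0$,
$$\mathbf 1[z=0]=\sum_k(-1)^k\binom zk,\qquad \mathbf 1[z\le1]=\sum_k(-1)^k(1-k)\binom zk .$$
Truncating either series before the term $k=r$ gives an error at most $(r+1)\binom zr$. By (3.3) with $\Phi=1$, the resulting errors in $\mathbb E[\Phi\mathbf 1_{\mathcal S}]$ vanish if $n\to\infty$ and then $r\to\infty$. We may thus sum (3.3), and find

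$$\mathbb E[\Phi\mathbf 1_{\mathcal S}]=e^{-\beta-\sum_ix_{ii}}\sum_\Gamma\varphi(\Gamma)\prod_{ij\in\Gamma}\bigl((1+x_{ij})e^{-x_{ij}}-1\bigr)+o(1).\tag{3.4}$$

PROOF OF THEOREM 1.1. Here $\rho=0$ and $J=0$. By (3.2) and (3.4), $\mathbb E[\Phi;\,G^*\text{ simple}]=e^{-\beta}\varphi(\varnothing)+o(1)$. Divide by the same formula for $\Phi=1$. □

PROOF OF THEOREM 1.3. Now $W(t)=-\delta t+\sum c_j\mathbf 1[E_j\le t]$. By Lemma 2.2, an excursion has length $\delta^{-1}\sum c_j$, summed over the indices it contains. Let $\mathbf H^*$ have independent edges, where $ij$ is absent with probability $e^{-y_{ij}}$ and $y_{ij}:=c_ic_j/\delta$. We claim that the partition of the indices into excursions is distributed as the partition into components of $\mathbf H^*$.

For finitely many indices this is the queueing description in [2, 6]. Customer $j$ arrives at time $E_j$ and is served for a time $c_j/\delta$, so the excursions are the busy periods. Each customer $j$ still to come arrives during the service of $i$ with probability $1-e^{-y_{ij}}$, independently. This is a breadth-first search of $\mathbf H^*$. In general, keep only the first $J'$ indices and let $J'\to\infty$. The components increase to those of $\mathbf H^*$. The truncated processes converge to $W$ locally uniformly, so by Lemma 2.2 the event that two given indices share an excursion also stabilizes. The claim follows.

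Thus $\varphi(\Gamma)$ is an expectation for the graph $\mathbf H^*\cup\Gamma$. The sum in (3.4) treats the pairs $i<j\le J$ independently. For each pair, the total weight is $(1+x_{ij})e^{-x_{ij}}$, and the absence of the edge has weight $e^{-y_{ij}}$. After division by $\mathbb P(\mathcal S)$, the edge is therefore absent with probability

$$\frac{e^{x_{ij}-y_{ij}}}{1+x_{ij}},$$

which is (1.6), by (3.1). Since $x_{ij}\le y_{ij}$, this differs from $e^{-y_{ij}}$ by at most $x_{ij}^2/2$, which is summable over all pairs. Hence the limiting graph given $\mathcal S$ tends to $\mathbf H$ in total variation as $J$ increases. Over the same range of $J$, the bound (3.2) tends to 0, while $\mathbb P(\mathcal S)$ stays bounded below by (2.1). Finally, $ma\,c_j/\delta\sim\sqrt m\,\theta_j/(1-\nu_0)$. □

**4. Extensions to other random graphs.** Let $G_p$ be obtained from $G(n,(d_i)_1^n)$ by keeping each edge independently with probability $p$. Put

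$$S:=\sum_id_i(d_i-1)(d_i-2),\qquad \varepsilon:=\frac{S^{2/3}}{m\nu}.$$

THEOREM 4.1. *Suppose that $m\to\infty$, $\liminf\nu>1$ and*

$$\Bigl(\sum_id_i^3\Bigr)^2=o\Bigl(m^2\sum_id_i^2\Bigr).\tag{4.1}$$

*Let $p=(1+\lambda_n\varepsilon)/\nu$ with $\lambda_n\to\lambda$. Suppose that $d_j/S^{1/3}\to c_j$ for every $j$, and that $\delta$, defined by* (1.4), *is positive. Then the conclusions of Theorem* 1.1 *hold for $G_p$, with $mS^{-1/3}$ in place of $mR^{-1/3}$.*

PROOF. By (4.1), $\varepsilon\to0$. Thus $p\sim1/\nu$, and $p$ is bounded away from 1. Since $(\sum d_i^2)^2\le m\sum d_i^3$, (4.1) also gives $\sum d_i^3=o(m^{5/3})$. In particular $\nu\le\Delta=o(m)$, so $pm\to\infty$. Let $r:=p^3S$. The Cauchy–Schwarz inequality gives $S\ge m\nu(\nu-1)$, whence $pm=O(r)$.

*Step 1: the degrees.* Let $d_i'$ be the degrees in $G_p$, with parameters $m',Q',R',S'$. Condition on the underlying graph. Then $m'/(pm)\xrightarrow{p}1$, $\mathbb ES'=r$, and $\mathbb EQ'=pm(p\nu-1)=(\lambda+o(1))r^{2/3}$. For any function $\psi$, the Efron–Stein inequality applied to the edges gives

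$$\operatorname{Var}\sum_i\psi(d_i')\le2p\sum_id_i\,\mathbb E\bigl(\psi(\xi_i+1)-\psi(\xi_i)\bigr)^2,\qquad \xi_i\sim\operatorname{Bi}(d_i-1,p).$$

Hence $\operatorname{Var}Q'\le8r+2pm=O(r)$ and $\operatorname{Var}S'\le18r(p\Delta+2)^2=O(r^{5/3})$. Also,
$$\sum_i\mathbb E(d_i'-pd_i)^4\le\sum_i(3p^2d_i^2+pd_i)=O(r),$$
so $\max_i|d_i'-pd_i|=o_p(r^{1/3})$.

Since $R'=S'-Q'$, we have $R'/r\xrightarrow{p}1$. The ordered sequence $(d_i')$ thus satisfies (1.3) in probability, with the given $\lambda$ and $c_j$. Moreover, $m'(R')^{-1/3}=(1+o_p(1))mS^{-1/3}$. Its maximum degree is $o_p(\sqrt{m'})$, because $r^{2/3}/(pm)\sim\varepsilon$.

It now suffices to show that, given $(d_i')$, the total variation distance between $G_p$ and $G(n,(d_i')_1^n)$ tends to 0 in probability. The theorem then follows by applying Theorem 1.1 conditionally, along subsequences on which these limits hold a.s.

*Step 2: a density.* Fix $(d_i')$. We may assume that $m-m'\ge m/C$. For a set $F$ of pairs of vertices, let $\mathcal N(F)$ be the number of simple graphs with degrees $d_i-d_i'$ and no edge in $F$. Given its degrees, $G_p$ equals a graph $H$ with probability proportional to $\mathcal N(H)$.

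Let $H$ now be the configuration multigraph with degrees $(d_i')$, and put $g:=\mathcal N(H)/\mathbb E\mathcal N(H)$, ignoring loops and multiplicities. The conditional law of $G_p$ is obtained by weighting $H$ by $g$ and then conditioning on simplicity. By (2.1), it is enough to prove that $\mathbb E|g-1|\to0$. As $\mathbb Eg=1$, this follows if $\operatorname{Var}\sqrt g\to0$.

*Step 3: forbidding one more pair.* Suppose that each vertex $k$ lies in at most $d_k'+1$ pairs of $F$. We claim that, for $i\ne j$,

$$\mathcal N(F)\le\Bigl(1+\frac{Cd_id_j}m\Bigr)\mathcal N(F\cup\{ij\}).\tag{4.2}$$

We use a switching, as in McKay [22]. Take a graph counted by $\mathcal N(F)$ that contains $ij$. Choose an oriented edge $uv$ with $u,v\notin\{i,j\}$ such that $iu$ and $jv$ are neither present nor in $F$. Replace $ij,uv$ by $iu,jv$.

There are at least $m-m'-2D$ choices, where $D$ is the sum of the $\Delta+3$ largest $d_k$. By Hölder's inequality, $D\le(\Delta+3)^{2/3}(\sum d_k^3)^{1/3}=o(m^{25/27})$. Each resulting graph is counted by $\mathcal N(F\cup\{ij\})$ and arises in at most $d_id_j$ ways. This proves (4.2).

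*Step 4: concentration.* Generate $H$ by ordering its $m'$ half-edges uniformly at random and pairing consecutive ones. Let $\hat H$ be obtained by transposing two independent uniform half-edges, and let $\hat g$ be the corresponding value of $g$. The random transposition walk has spectral gap $2/m'$ [12]. By the Poincaré inequality and reversibility,

$$\operatorname{Var}\sqrt g\le\frac{m'}2\,\mathbb E\bigl(\sqrt g-\sqrt{\hat g}\bigr)_+^2 .$$

The multigraph $\hat H$ has at most two new edges, $ij$ and $kl$. Removing forbidden pairs can only increase $\mathcal N$, so (4.2) yields
$$\bigl(\sqrt g-\sqrt{\hat g}\bigr)_+\le C\sqrt g\,\frac{d_id_j+d_kd_l}{m}.$$
*Whatever $H$ is*, each new edge joins one transposed half-edge to the old partner of the other, and these two are independent and uniform. Therefore

$$\operatorname{Var}\sqrt g\le\frac{Cm'}{m^2}\Bigl(\frac1{m'}\sum_id_i'd_i^2\Bigr)^2=O_p\Biggl(\frac{p\,(\sum d_i^3)^2}{m^3}\Biggr).$$

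Since $p=O(m/\sum d_i^2)$, this tends to 0 in probability by (4.1). □

4.1. *Regular graphs of growing degree.* Joos and Perarnau [19] showed that critical percolation on a random $d$-regular graph has components of order $n^{2/3}$, also when $d$ grows. Condition (4.1) here reads $d=o(\sqrt n)$, and we obtain the limit law in this range.

COROLLARY 4.2. *Let $3\le d=o(\sqrt n)$, and put $S=nd(d-1)(d-2)$ and*
$$p=\frac1{d-1}\Bigl(1+\frac{\lambda S^{2/3}}{nd(d-1)}\Bigr).$$
*Then the ordered component sizes after percolation on a uniform $d$-regular graph, divided by $ndS^{-1/3}$, converge in distribution to the ordered excursion lengths of $B(t)+\lambda t-t^2/2$.*

For fixed $d$, this is the theorem of [24] after a change of scale.

4.2. *Power law degrees.* Let $d_j=\lfloor\alpha(n/j)^{1/(\gamma-1)}\rfloor$ with a constant $\alpha\ge3$, increasing $d_1$ by 1 if parity requires it. For $\gamma>3$ we have $\sum d_i^2=O(n)$ and $\sum d_i^3=o(n^{3/2})$. For $\gamma=3$ these sums are of orders $n\log n$ and $n^{3/2}$. Thus (4.1) holds in both cases, and evaluating $S$ gives the following.

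COROLLARY 4.3. *Theorem* 4.1 *applies for every $\gamma\ge3$ and every $\lambda$, with these orders of magnitude and parameters:*

| | Component size | Relative width $\varepsilon$ | Limit |
|---|---|---|---|
| $\gamma>4$ | $n^{2/3}$ | $n^{-1/3}$ | $\sigma=1$ |
| $\gamma=4$ | $n^{2/3}(\log n)^{-1/3}$ | $n^{-1/3}(\log n)^{2/3}$ | $\sigma=1$ |
| $3<\gamma<4$ | $n^{(\gamma-2)/(\gamma-1)}$ | $n^{(3-\gamma)/(\gamma-1)}$ | $\sigma=0,\ c_j\propto j^{-1/(\gamma-1)}$ |
| $\gamma=3$ | $n^{1/2}$ | $1/\log n$ | $\sigma=0,\ c_j\propto j^{-1/2}$ |

The first and third rows are known [10, 11]. The two boundary cases are, as far as we know, new for uniform graphs. For $\gamma<3$, condition (4.1) fails. In related models with independent edges, the ban on multiple edges is then known to change the nature of the transition [4].
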